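\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corr}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{0pt}{-3ex
plus -1ex minus -0.2ex}{-2mm}{\normalfont\bfseries}}
\makeatother
\renewcommand{\labelenumi}{{\normalfont(\roman{enumi})}}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\calo}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\RR}{\mathcal R}
\newcommand{\Rb}{\overline{\mathcal R}}
\newcommand{\Rh}{\widehat{\mathcal R}}
\newcommand{\m}{\mathfrak m}
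\newcommand{\Per}{\operatorname{\sf Per}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Der}{\operatorname{Der}}

\title{Fedosov quantization and the exponential\\ of the Planck constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We study smooth affine symplectic varieties of logarithmic Kodaira
dimension zero whose symplectic form has logarithmic poles at
infinity. To such a variety we attach a one-parameter subgroup
$\gamma(h)$ in a semi-abelian variety, and we construct a quantization
whose defining relations are algebraic functions of $\gamma(h)$. If the
Picard group is finite, this is the canonical Fedosov quantization; in
general, it is canonical on a dense open subset. For forms coming from
$K_2$, the relations are algebraic in $q=e^h$.
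\end{abstract}

\tableofcontents

\section*{Introduction}

The torus with the form $d\log x\wedge d\log y$ is quantized by the
relation $xy=qyx$. The complement to a smooth cubic curve $E$ in the
projective plane is quantized by a Sklyanin algebra, which depends on a
point of $E$ (see \cite{ATV}). In both cases one has an algebraic family
of finitely presented algebras. Its base is an algebraic group, and the
Planck constant $h$ is a linear coordinate on the Lie algebra of this
group.

The general theory sees nothing of this. The construction of B. Fedosov
\cite{Fe}, carried over to algebraic varieties by R. Bezrukavnikov and
D. Kaledin \cite{BK}, classifies the quantizations of an affine
symplectic variety by their periods and singles out a canonical one. But
it only produces formal power series in $h$. At the end of \cite{BK},
the authors ask whether compactness can be used to get something
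non-formal. M. Kontsevich \cite{K1} had shown that a suitable Poisson
compactification allows one to describe a quantization by finitely many
power series. He conjectured that for quadratic brackets these series
converge, predicted the exponential and the elliptic functions in the
two examples above, and asked what the functions are in general. He
later proposed to compute them by Hodge theory \cite{K2}.

As far as we know, the answers in the literature concern special classes
of varieties. A. Lindberg and B. Pym \cite{LP} have developed the Hodge
theory of logarithmic Poisson manifolds and applied it to tori.
M. Matviichuk, B. Pym and T. Schedler \cite{MPS} have computed the
quantization, and proved its convergence, for Poisson structures on
projective space which have a filtered log symplectic toric
degeneration. There are also many direct constructions of
$q$-deformations, for instance for cluster algebras \cite{BZ} and for
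log Calabi--Yau surfaces \cite{Bo}.

\bigskip

In this paper we show that the two examples are instances of a general
theorem. It applies to every affine log Calabi--Yau variety $U$ with a
logarithmic symplectic form, of any dimension. We do not assume a torus
action, a toric chart or a smooth Poisson compactification. The group is
a semi-abelian variety $G$, and it can be read off from the deepest
strata of the boundary of $U$.

The proof has three steps. First, we degenerate $U$, in a {\em smooth}
family of symplectic manifolds, to torus bundles over abelian varieties.
The relative and equivariant theory of \cite{BK} applies to this family.
Second, the torus bundles carry flat symplectic connections, so that
their canonical quantizations can be written down in terms of theta
functions. This is where $G$ comes from. Third, the period of a
quantization is determined, up to divisor classes, by its restrictions
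to the torus bundles. This turns a transcendental condition on the
period into a finite system of polynomial equations over the function
field of $G$, and we solve the system by Greenberg's approximation
theorem.

The words ``up to divisor classes'' mark the limit of our result. When
$\Pic U$ is infinite, we do obtain an algebraic family, but we only
prove that it is canonical on a dense open subset of $U$. We also say
nothing about projective symplectic manifolds.

Several ingredients are borrowed. The Fedosov construction for
logarithmic forms is a case of the work of R. Nest and B. Tsygan
\cite{NT}. Recovering the parameters of an algebra from a twisted
coordinate ring at infinity is the method of M. Artin, J. Tate and
M. Van den Bergh \cite{ATV}, \cite{AV}. Our proof of smoothness is
modelled on the product decompositions of Kaledin \cite{Ka} and on the
equisingularity theorem of Y. Namikawa \cite{Na}.

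\section{Statements and definitions.}

\subsection{Notation.}
We work over $\C$. For a smooth morphism $M\to S$ with a relative
symplectic form $\Omega$, quantizations of $M/S$ are understood in the
sense of \cite{BK}. These are flat and complete sheaves of
$\calo_S[[h]]$-algebras $\D$ with $\D/h\D=\calo_M$, whose commutator
induces the Poisson bracket. The Poisson bivector is denoted by
$\Theta$. A quantization has a {\em period}
$$
\Per(\D)\in[\Omega]+hH^2_{DR}(M/S)[[h]],
$$
which is compatible with base change and with restriction to open
subsets. The quantization is {\em canonical} if $\Per(\D)=[\Omega]$. By
\cite[Theorem 1.8]{BK}, an affine symplectic manifold has exactly one
canonical quantization up to isomorphism.

We follow \cite{Ko} for singularities of pairs. Hodge theory, including
the hard Lefschetz theorem, will be used for projective orbifolds; see
\cite[\S1]{St}.

\subsection{Assumptions.}
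Let $U$ be a smooth connected affine variety of dimension $2n>0$ with a
symplectic form $\Omega$.

\begin{defn}\label{log}
The pair $\langle U,\Omega\rangle$ is {\em of logarithmic type} if
$\Omega$ has logarithmic poles on a simple normal crossing (snc)
compactification of $U$, and the logarithmic Kodaira dimension of $U$ is
zero.
\end{defn}

Neither condition depends on the compactification. Here are two sources
of examples.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item Take a Fano manifold with a generically non-degenerate Poisson
structure whose degeneracy divisor is log canonical, and let $U$ be the
complement to this divisor. The poles of $\Omega$ on a resolution are
logarithmic by \cite[Theorem 1.5]{GKKP}. If the Fano manifold has Picard
number one, for instance if it is a projective space, then $\Pic U$ is
finite.
\item Take any $U$ which contains an open torus on which
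$\Omega=\sum c_{ij}\,d\log x_i\wedge d\log x_j$ with constant $c_{ij}$.
This includes the smooth affine cluster varieties with a compatible
symplectic form.
\end{enumerate}

\subsection{Definitions.}\label{dfn}
From now on, $\langle U,\Omega\rangle$ is of logarithmic type.

\begin{defn}\label{min}
A {\em minimal compactification} of $U$ is a normal projective variety
$X\supset U$ with boundary divisor $D=D_1+\dots+D_r$ such that
\begin{enumerate}
\item the pair $(X,D)$ is dlt, and $\Omega^n$ trivializes $K_X+D$;
\item every $D_i$ is $\Q$-Cartier, and some combination of the $D_i$
with positive coefficients is ample.
\end{enumerate}
\end{defn}

Minimal compactifications always exist (Lemma~\ref{mmp}), and we fix
one. For $a\in\Z^r$ put $D_a=\sum a_iD_i$. Fix an $r$-dimensional
rational polyhedral cone whose non-zero points $a$ have all $a_i>0$ and
$D_a$ ample, and let $\Gamma$ be the monoid of its integral points. The
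filtration of $\calo(U)$ by orders of poles has the finitely generated
Rees algebra
$$
\Rb=\bigoplus_{a\in\Gamma}H^0(X,\calo(D_a)).
$$
Denote by $t^a\in\Rb_a$ the element given by the function $1$.

\begin{defn}
Let $R\subset\C[[h]]$ be a discrete valuation ring which contains $\C$,
with maximal ideal $\m$ and completion $\C[[h]]$. A {\em filtered
quantization} of $U$ over $R$ consists of a $\Gamma$-graded $R$-algebra
$\RR$ whose components are free of finite rank, an isomorphism
$\RR/\m\RR\cong\Rb$, and central liftings $t^a\in\RR_a$ with
$t^at^b=t^{a+b}$. We require that the $\m$-adic completion $\widehat A$
of the algebra $A=\RR/(t^a-1)_{a\in\Gamma}$ be a quantization of
$\langle U,\Omega\rangle$.
\end{defn}

The algebra $A$ is the union of the modules $\RR_a$. It is flat over
$R$, and $A/\m A=\calo(U)$, so the last requirement only concerns the
Poisson bracket. For $R=\C[[h]]$, this is a version of the semi-formal
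deformations of \cite{K1}.

A {\em stratum} of $X$ is a component of an intersection
$D_I=\bigcap_{i\in I}D_i$. A stratum is {\em minimal} if it meets no
$D_j$ with $j\notin I$. We will see that every minimal stratum is an
abelian variety, possibly a point. In Section~\ref{par} we use these
strata to define a semi-abelian variety $G$ and a holomorphic
homomorphism
$$
\gamma:\C\to G
$$
with Zariski dense image, which we call the {\em quantum parameter}.
When the minimal strata are points, the definition is as follows. Near
each of them $X$ is smooth, and the local equations $x_1,\dots,x_{2n}$
of the boundary satisfy $\{x_i,x_j\}=(p_{ij}+\dots)x_ix_j$ with
$p_{ij}\in\C$. Then $\gamma(h)$ is the collection of all the numbers
$e^{hp_{ij}}$.

Denote by $K_\gamma=\gamma^*\C(G)\subset\C((h))$ the field of rational
functions of the quantum parameter. Denote by $R_\gamma\subset\C[[h]]$
the ring of power series which are algebraic over $K_\gamma$.

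\subsection{Statements.}
Our main result is the following.

\begin{theorem}\label{main}
Let $\langle U,\Omega\rangle$ be of logarithmic type. Then there exists
a finitely presented filtered quantization $\RR$ of $U$ over the ring
$R_\gamma$ with the following properties.
\begin{enumerate}
\item All the coefficients of the series $\Per(\widehat A)-[\Omega]$ lie
in the span of the divisor classes in $H^2_{DR}(U)$. Thus $\widehat A$
is canonical on a dense open subset of $U$. If $\Pic U$ is finite, then
$\widehat A$ is the canonical quantization of $U$.
\item Let $\overline K$ be an algebraic closure of $\C((h))$. If the
graded algebra $\RR\otimes\overline K$, together with the elements
$t^a$, can be defined over an algebraically closed field $L$ with
$\C\subset L\subset\overline K$, then $L\supset K_\gamma$.
\end{enumerate}
\end{theorem}

So the relations of $A$ are algebraic functions of $\gamma(h)$, and by
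(ii) no part of the quantum parameter can be dropped. In particular, the
quantization is not formal.

\begin{corr}\label{an}
The coefficients of the defining relations of $\RR$ converge near $h=0$.
They extend to finitely valued functions on the whole plane $\C$, with a
discrete set of poles and branch points, and the set of their branches
is periodic with respect to $\operatorname{Ker}\gamma$. For every
$h\in\C$ outside of a countable set, each branch defines a filtered
$\C$-algebra whose filtered pieces have the same dimensions as those of
$\calo(U)$.
\end{corr}

\begin{corr}\label{k2}
Assume in addition that $\Omega$ comes from $K_2$, that is,
$\Omega=\sum c_k\,d\log f_k\wedge d\log g_k$ for some $c_k\in\Q$ and
rational functions $f_k$, $g_k$. Then $R_\gamma$ is the ring of power
series algebraic over $\C(q)$, where $q=e^h$.
\end{corr}

Section~\ref{prel} collects what we need from \cite{BK}.
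Section~\ref{bd} deals with the geometry of the boundary and contains no
quantization. The quantum parameter is constructed in Section~\ref{par}.
The algebra $\RR$ is constructed in Section~\ref{app}, where we also
prove (i). Part (ii) and the corollaries are proved in
Section~\ref{comp}. Section~\ref{dis} lists the questions that we leave
open.

\section{Preliminaries on the period map.}\label{prel}

\subsection{Equivariant quantizations.}
Let $S$ be a smooth affine variety, and let $M/S$ be symplectic. Assume
that a torus $T$ acts compatibly on $M$ and $S$ and preserves $\Omega$.
A quantization $\D$ is {\em equivariant} if $T$ acts on it, algebraically
modulo every power of $h$, compatibly with the actions on $M$ and $S$,
and trivially on $h$.

\begin{prop}\label{eq}\mbox{}
\begin{enumerate}
\item If $H^i(M,\calo_M)^T=0$ for $i=1,2$, then $M/S$ has an equivariant
canonical quantization.
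\item If the map $H^1_{DR}(M/S)^T\to H^1(M,\calo_M)^T$ is surjective,
then two equivariant quantizations with the same period are
equivariantly isomorphic.
\end{enumerate}
\end{prop}

\begin{proof}
This is the argument of \cite[\S4]{BK}, in the equivariant form
indicated in \cite[\S6.1]{BK}; see also \cite[\S2]{Lo}, where the group
acts on the base. We recall it to show where the hypotheses are used.

Let $W$ be the formal Weyl algebra. A quantization is a lifting of the
Harish-Chandra torsor of formal Darboux coordinates to the pair
$\langle\Aut W,\Der W\rangle$, and it is built one power of $h$ at a
time. Let $\mathcal H$ be the flat pro-bundle associated to the module
of Hamiltonian vector fields on the formal disc. This module is the
quotient of functions by constants, so that we have an exact sequence
\begin{multline*}
H^1_{DR}(M/S)\to H^1(M,\calo_M)\to H^1_{DR}(\mathcal H)
\xrightarrow{\ \delta\ }\\
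\xrightarrow{\ \delta\ }H^2_{DR}(M/S)\to H^2(M,\calo_M)\to
H^2_{DR}(\mathcal H).
\end{multline*}
It is shown in \cite[\S4]{BK} that at the $k$-th step the obstruction
lies in the image of the last map. If it vanishes, the liftings form a
torsor over $H^1_{DR}(\mathcal H)$, and moving a lifting by $u$ adds
$\delta(u)h^k$ to the period modulo $h^{k+1}$.

All these groups are computed by the \v Cech--de Rham complexes of a
$T$-stable affine cover, on which taking $T$-invariants is exact. Hence
equivariant liftings are governed in the same way by the invariant part
of the sequence. In case (i) there are no obstructions and $\delta$ is
surjective, so the period can be kept equal to $[\Omega]$. In case (ii)
$\delta$ is injective, so an isomorphism constructed at one step extends
to the next one.
\end{proof}

\subsection{Flat connections.}
Let $M$ be a symplectic manifold over $\C$ with a flat torsion-free
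connection $\nabla$ which preserves $\Omega$. The {\em Moyal product}
$$
f*g=\sum_{k\geq0}\frac{h^k}{2^kk!}\,
\Theta^{\otimes k}(\nabla^kf,\nabla^kg)
$$
turns $\calo_M[[h]]$ into a quantization. The following is well known.

\begin{lemma}\label{moyal}
This quantization is canonical.
\end{lemma}

\begin{proof}
The connection makes the bundle of symplectic frames into a
Harish-Chandra torsor over the pair
$\langle Sp(2n),\mathfrak{sp}(2n)\ltimes\C^{2n}\rangle$. This pair acts
on $W$, and the Moyal product corresponds to the induced torsor over
$\langle\Aut W,\Der W\rangle$. By definition, the period is the
obstruction to lifting the latter torsor to the central extension
$h^{-1}W$ of $\Der W$. Linear and symmetrized quadratic Hamiltonians,
divided by $h$, lift the action of our pair to $h^{-1}W/h^{-1}\C$.
Therefore the period reduces to its constant term.
\end{proof}

\section{The boundary.}\label{bd}

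\subsection{Minimal compactifications.}

\begin{lemma}\label{mmp}
The variety $U$ has a minimal compactification.
\end{lemma}

\begin{proof}
Since $U$ is affine, it has an snc compactification $(X',D')$ with an
ample effective divisor $H$ whose support is $D'$. The form $\Omega^n$
is a section of $K_{X'}+D'$. Its zero divisor $E$ is supported in $D'$,
and $\kappa(E)=0$. Take a small rational $\varepsilon>0$ and a general
effective $H'\sim_\Q\varepsilon H$, and put
$\Delta=D'-\varepsilon H+H'$. Then $K_{X'}+\Delta\sim_\Q E$, and the
pair $(X',\Delta+F)$ is klt for all small $\Q$-divisors $F$ supported in
$D'$.

By \cite[Corollary 1.1.5]{BCHM}, the small $F$ with $E+F$
pseudo-effective fall into finitely many polyhedral regions according to
the ample model of $E+F$. Hence there is a non-empty open set of ample
divisors $F$ with positive coefficients, with $0$ in its closure, on
which this model is the same birational contraction
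$\phi:X'\dashrightarrow X$. For such $F$, the divisor $\phi_*(E+F)$ is
ample. Since $F$ ranges over an open set, all the components of
$D=\phi_*D'$ are $\Q$-Cartier.

Letting $F$ tend to $0$, we see that $\phi$ is $E$-non-positive and that
$\phi_*E$ is nef. Thus $(X,\phi_*\Delta)$ is klt with big boundary, and
$\kappa(\phi_*E)=0$. By the base point free theorem $\phi_*E$ is
semiample, so that $\phi_*E=0$. In particular, $\phi_*F$ is ample.

Since $F$ is ample, $\phi$ is an open embedding outside of $E$. Thus
$U\subset X$. The complement to the affine open subset $U$ has pure
codimension one, so it equals $D$. The form $\Omega^n$ trivializes both
$K_X+D$ and $K_{X'}+D'-E$, so that the pairs $(X,D)$ and $(X',D'-E)$
have the same discrepancies. The second pair is log canonical, and its
log canonical centers are the strata of $D'$ not contained in $E$. At
their generic points $\phi$ is an isomorphism. Therefore $(X,D)$ is dlt.
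\end{proof}

For any minimal compactification and non-zero $c\in\Gamma$, the pair
$(X,D-\varepsilon D_c)$ is klt with anti-ample log canonical class. The
Kawamata--Viehweg theorem gives
\begin{equation}\label{kv}
H^i(X,\calo(D_a))=0\qquad\text{for all }i>0,\ a\in\Gamma,
\end{equation}
including $a=0$.

\subsection{The Rees family.}
Put
$$
Y=\Spec_X\bigoplus_{a\in\Z^r}\calo_X(D_a),
$$
and let $p:Y\to X$ be the projection. The torus $T=\gm^r$ acts on $Y$
with finite stabilizers and quotient $X$. The section $1$ of
$\calo(D_i)$ is a function $t_i$ on $Y$ whose weight is the basis vector
$e_i$. These functions define an equivariant map
$$
t:Y\to S=\mathbb A^r.
$$
Over the open orbit in $S$ we have $Y=U\times T$, and the fiber of $t$
over $(1,\dots,1)$ is $U$.

\begin{prop}\label{smooth}
The map $t$ is smooth, and $\Omega$ extends to a $T$-invariant
symplectic form on $Y/S$.
\end{prop}

\begin{proof}
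Locally in the \'etale topology, $Y$ is the product of $T$ with a finite
cover of an open subset of $X$ which is \'etale in codimension one.
Hence the pair $(Y,\sum\operatorname{div}t_i)$ is dlt, and $Y$ is
Cohen--Macaulay. By \cite[Theorems 4.16 and 4.19]{Ko}, the intersections
of the Cartier divisors $\operatorname{div}t_i$ are normal, have the
expected dimension, and are klt away from the remaining divisors. Thus
$t$ is flat with klt fibers.

Over the snc locus of $(X,D)$, the map $p$ is a $T$-torsor, $t$ is
smooth, and
\begin{equation}\label{forms}
\Omega^1_{Y/S}\cong p^*\Omega^1_X(\log D).
\end{equation}
The form $\Omega$ has at most a logarithmic pole along every divisor
over $X$, and $\Omega^n$ trivializes $K_X+D$. So $\Omega$ defines an
invariant relative symplectic form outside of codimension $2$ in $Y$. By
normality, the Poisson bracket extends to the whole of $Y$, and the
symplectic form extends to the locus where $t$ is smooth. It remains to
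prove that the fibers of $t$ are smooth.

Let $y\in Y$ be a point, let $N$ be the fiber through $y$, and let $I$
be the set of $i$ with $t_i(y)=0$. Let $\xi$ be the vector field which
acts on functions of weight $a$ as multiplication by $\sum_{i\in I}a_i$.
It is tangent to $N$ and preserves $\Omega$, so that $\iota_\xi\Omega$
is a closed $1$-form on the smooth locus of $N$. By
\cite[Theorem 1.4]{GKKP}, this form extends to a resolution of $N$.
Since $N$ has rational singularities, the exponential sequence shows
that the preimage of a small contractible Stein neighborhood of $y$ in
the resolution has no first cohomology. Hence the form is exact near
$y$. In other words, $\xi|_N=\{f,-\}$ for a germ $f$ of a holomorphic
function.

Let $O$ be the completed local ring at $y$ of the subvariety defined by
$t_j=t_j(y)$, $j\notin I$. Let $J\subset O$ be the ideal generated by
$t_i$, $i\in I$. Lift $f$ to $O$, and put $\eta=\xi-\{f,-\}$. Then
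$\eta(O)\subset J$ and $\eta(t_i)=t_i$ for $i\in I$. Thus $\eta$ acts on
$J^k/J^{k+1}$ as multiplication by $k$, and the subring
$\operatorname{Ker}\eta$ maps isomorphically onto $O/J$. Since the $t_i$
form a regular sequence, we get
$$
O\cong(O/J)[[t_i:i\in I]].
$$
The maximal ideal of $O/J$ generates a prime ideal in $O$ which contains
none of the $t_i$. The localization of $O$ at this ideal is regular,
because $U$ is smooth, and it is faithfully flat over $O/J$. Therefore
$O/J$ is regular.
\end{proof}

It follows that $[Y/T]$ is a smooth proper orbifold with coarse space
$X$ and snc boundary, and \eqref{forms} holds on this orbifold.

\subsection{Minimal strata.}\label{strata}
Let $Z$ be a minimal stratum, a component of $D_I$. Let $s\in S$ be the
point with $s_i=0$ for $i\in I$ and $s_j=1$ for $j\notin I$. Its
stabilizer is the subtorus $T_I=\gm^I$. Denote by $N_Z$ the component of
the fiber $t^{-1}(s)$ which lies over $Z$. This is a symplectic manifold
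with an action of $T_I$.

\begin{prop}\label{ab}
The stratum $Z$ is isomorphic to an abelian variety, and $N_Z\to Z$ is a
$T_I$-torsor. Functions pulled back from open subsets of $Z$ Poisson
commute with each other.
\end{prop}

\begin{proof}
The quotient $\mathcal Z=[N_Z/T_I]$ is a smooth proper orbifold with
coarse space $Z$. Its generic stabilizer is trivial, since $X$ is smooth
at the generic point of $Z$. Let $L_i$, $i\in I$, be the line bundles on
$\mathcal Z$ which correspond to the characters $e_i$. Invariant vector
fields on $N_Z$ form the Atiyah extension
$$
0\to\mathfrak t_I\otimes\calo_{\mathcal Z}\to\E\to\T_{\mathcal Z}\to0,
$$
whose class is given by the Chern classes $c_1(L_i)$. The bivector
$\Theta$ is a non-degenerate section of $\Lambda^2\E$, so that
$\mathcal Z$ has a nowhere vanishing volume form $\nu$.

Let $\Theta_Z$ be the image of $\Theta$ in $\Lambda^2\T_{\mathcal Z}$.
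Since it lifts to $\Lambda^2\E$, its contraction with each $c_1(L_i)$
vanishes in $H^1(\T_{\mathcal Z})$. Equivalently, the holomorphic form
$\iota_{\Theta_Z}\nu$ of degree $\dim Z-2$ is annihilated by each
$c_1(L_i)$. But $Z$ does not meet $D_j$ for $j\notin I$, so some
combination of the $c_1(L_i)$ is ample. By the hard Lefschetz theorem,
$\Theta_Z=0$. This proves the last claim.

Now the surjection $\E^*\cong\E\to\T_{\mathcal Z}$ factors through
$\mathfrak t_I^*\otimes\calo_{\mathcal Z}$, so that $\T_{\mathcal Z}$ is
generated by global vector fields. Their flows act transitively on
$\mathcal Z$. Hence all the stabilizers are trivial, and $\mathcal Z=Z$.
The tangent bundle of $Z$ is globally generated with trivial
determinant, so it is trivial, and $Z$ is an abelian variety.
\end{proof}

\subsection{Residues.}
The manifolds $N_Z$ see all of the second cohomology except for the
divisor classes.

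\begin{prop}\label{res}
Assume that a class $m\in H^2_{DR}(Y/S)^T$ restricts to zero on $N_Z$
for every minimal stratum $Z$. Then the restriction of $m$ to $U$ is a
linear combination of divisor classes.
\end{prop}

\begin{proof}
We first claim that for any two strata $W'\subset W$, the map
$H^1(W,\C)\to H^1(W',\C)$ is injective. We may assume that $W'$ is a
divisor in $W$. By adjunction, $W$ with its boundary is a dlt log
Calabi--Yau pair. For such a pair, every boundary component of
coefficient one dominates any non-uniruled variety dominated by $W$
\cite[Proposition 19]{KX}. If the claim were false, the map from $W$ to
the cokernel of $\operatorname{Alb}W'\to\operatorname{Alb}W$ would be
non-constant and would contract $W'$ to a point. Its image is not
uniruled, which is a contradiction.

By \eqref{forms}, $H^2_{DR}(Y/S)^T$ is the second hypercohomology group
of the complex $C=\Omega^\bullet(\log D)$ on the orbifold $[Y/T]$. This
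complex has the weight filtration $C_0\subset C_1\subset\dots$, and
residues identify $C_k/C_{k-1}$ with the sum of the de Rham complexes of
the strata of codimension $k$, shifted by $k$ (see \cite[\S3.1]{De}).
The restriction of $C$ to a minimal stratum $Z\subset D_I$ is the
complex $C^Z$ of $T_I$-invariant forms on $N_Z$. It is a direct summand
in the de Rham complex of $N_Z$, so that $m$ vanishes in
$\mathbb H^2(C^Z)$. The induced filtration on $C^Z$ has the quotients
$\Lambda^k\C^I\otimes\Omega^\bullet_Z[-k]$, and on the quotients the map
$C\to C^Z$ is the restriction to $Z$.

The complex $C/C_1$ starts in degree $2$. The image of $m$ in
$\mathbb H^2(C/C_1)$ is a collection of constants, one for each stratum
of codimension two. Each of these strata contains a minimal one, so the
constants vanish. Thus $m$ comes from a class $m_1\in\mathbb H^2(C_1)$.
Since $\mathbb H^1(C^Z/C^Z_1)=0$, the class $m_1$ vanishes in
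$\mathbb H^2(C_1^Z)$. Hence its residue in $H^1(D_i,\C)$ vanishes on the
minimal strata in $D_i$, and by the claim this residue is zero.

We conclude that $m$ comes from $\mathbb H^2(C_0)=H^2(X,\C)$. Since
$H^2(X,\calo_X)=0$ by \eqref{kv}, this group is spanned by divisor
classes.
\end{proof}

\section{The quantum parameter.}\label{par}

\subsection{Flat coordinates.}
Keep the notation of Subsection~\ref{strata}. Choose an origin in $Z$,
and write $Z=V/\Lambda$. By the Appell--Humbert theorem, the sections of
$L_i$ are the functions $\theta$ on $V$ with
$\theta(z+\lambda)=j_i(\lambda,z)\theta(z)$, where
$$
j_i(\lambda,z)=\chi_i(\lambda)
\exp\left(\pi H_i(z,\lambda)+\tfrac\pi2H_i(\lambda,\lambda)\right).
$$
Here $H_i$ is a Hermitian form, linear in the first argument, and
$\chi_i$ is a semicharacter. The manifold $N_Z$ is the quotient of
$V\times T_I$ by the transformations
$(z,w_i)\mapsto(z+\lambda,j_i(\lambda,z)^{-1}w_i)$. By
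Proposition~\ref{ab}, the Poisson bracket has the form
$$
\{f,g\}=0,\qquad\{w_i,f\}=(\partial_{v_i}f)\,w_i,\qquad
\{w_i,w_j\}=p_{ij}(z)\,w_iw_j,
$$
where $f$, $g$ are functions on $V$. The vector fields $v_i$ descend to
$Z$, so that $v_i\in V$.

\begin{lemma}
The functions $p_{ij}$ are constant.
\end{lemma}

\begin{proof}
Invariance of the bracket under $\Lambda$ means that
$$
p_{ij}(z+\lambda)-p_{ij}(z)=\pi H_i(v_j,\lambda)-\pi H_j(v_i,\lambda).
$$
Hence $dp_{ij}$ is periodic, and therefore constant. Then the left-hand
side is linear in $\lambda$, while the right-hand side is antilinear.
Since $\Lambda$ spans $V$ over $\mathbb R$, both sides vanish.
\end{proof}

In the coordinates $z$, $\log w_i$, the group $\Lambda$ acts by affine
maps and $\Theta$ is constant. We obtain a flat torsion-free symplectic
connection on $N_Z$. It is $T_I$-invariant, hence algebraic by GAGA
applied to $Z$. Denote by $\D_Z$ the corresponding Moyal quantization.
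For $a,b\in\Z^I$, put $v_a=\sum a_iv_i$ and
$p(a,b)=\sum p_{ij}a_ib_j$. The product in $\D_Z$ is
\begin{equation}\label{prod}
\theta w^a*\theta'w^b=e^{hp(a,b)/2}\,
\theta\left(z-\tfrac h2v_b\right)
\theta'\left(z+\tfrac h2v_a\right)w^{a+b}.
\end{equation}

\begin{lemma}\label{uniq}
The quantization $\D_Z$ is canonical, and every $T_I$-equivariant
canonical quantization of $N_Z$ is equivariantly isomorphic to $\D_Z$.
\end{lemma}

\begin{proof}
The first claim is Lemma~\ref{moyal}. We have
$H^1(N_Z,\calo)^{T_I}=H^1(Z,\calo_Z)$, and $H^1_{DR}(Z)$ maps onto this
group. So Proposition~\ref{eq}~(ii) applies.
\end{proof}

\subsection{The group.}
Put $P_i=L_i\otimes[-1]^*L_i^{-1}$. This line bundle is trivialized at
the origin and lies in $\Pic^0Z$. Its factor of automorphy is
$j_i(\lambda,z)/j_i(-\lambda,-z)=\chi_i(\lambda)^2$, a character of
$\Lambda$. Order the set $I$. Let $G_Z$ be the fibered product over
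$Z^I$ of the $\gm$-torsors associated to the line bundles
\begin{equation}\label{tors}
\operatorname{pr}_j^*P_i\otimes\operatorname{pr}_i^*P_j^{-1},
\qquad i,j\in I,\quad i<j.
\end{equation}
By the Weil--Barsotti formula, $G_Z$ is a semi-abelian variety. As a
complex Lie group, it is the quotient of $V^I\times\prod_{i<j}\C^*$ by a
discrete subgroup isomorphic to $\Lambda^I$. Hence the formula
$$
\gamma_Z(h)=\left(\left(\tfrac h2v_i\right)_{i\in I},\
\left(e^{hp_{ij}}\right)_{i<j}\right)
$$
defines a homomorphism $\gamma_Z:\C\to G_Z$.

\begin{defn}
The {\em quantum parameter} is the homomorphism
$\gamma=(\gamma_Z):\C\to\prod_ZG_Z$, where $Z$ runs over the minimal
strata. The group $G$ is the Zariski closure of its image.
\end{defn}

From now on, we write $R$ for the ring $R_\gamma$ of
Subsection~\ref{dfn}.

\begin{lemma}\label{hens}
The ring $R$ is an excellent henselian discrete valuation ring with
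completion $\C[[h]]$. The Taylor series of $\gamma$ at $h=0$ is a point
of $G(R)$.
\end{lemma}

\begin{proof}
Since $\Theta\neq0$ on $N_Z$, we have $\gamma'(0)\neq0$. Thus $K_\gamma$
contains a series of valuation one. It follows that $R$ is a discrete
valuation ring which is dense in $\C[[h]]$. It is excellent because the
characteristic is zero. It is henselian because it is algebraically
closed in $\C[[h]]$. Finally, $\gamma^*$ maps the local ring of $G$ at
the identity into $K_\gamma\cap\C[[h]]\subset R$.
\end{proof}

\subsection{Twisted coordinate rings.}
For an equivariant quantization, we denote by $H^0(\D)_a$ the module of
global sections of weight $a$.

\begin{prop}\label{model}
There exists an $\mathbb N^I$-graded $R$-algebra $B^Z$, whose components
are free of finite rank, such that
$$
B^Z\otimes_R\C[[h]]\cong\bigoplus_{b\in\mathbb N^I}H^0(N_Z,\D_Z)_b.
$$
\end{prop}

\begin{proof}
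We show that the right-hand side is a twisted multi-homogeneous
coordinate ring in the sense of \cite{AV}, \cite{Ch}, and that the data
which define it are rational over $R$.

Let $\tau_i\in Z(R)$ be the image of $\frac h2v_i$. Let $\B_i$ be the
invertible bimodule over the structure sheaf of $Z_R$ given by the line
bundle $L_i$, on which a function $f$ acts on the left by $f(z-\tau_i)$
and on the right by $f(z+\tau_i)$. For $b\in\mathbb N^I$, let $\B_b$ be
the tensor product of the bimodules $\B_i^{\otimes b_i}$, taken in
increasing order of $i$. By \eqref{prod}, the part of $\D_Z$ of weight
$0$ is $\calo_Z[[h]]$, and its part of weight $e_i$ is the completion of
$\B_i$. Multiplication identifies the completion of $\B_b$ with the part
of weight $b$. The product in $\D_Z$ is then obtained by reordering the
factors with the help of the commutation isomorphisms
$$
c_{ij}:\B_i\otimes\B_j\to\B_j\otimes\B_i,\qquad i<j.
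$$
These are defined on the completions, hence over $\C[[h]]$ by formal
GAGA. We claim that they are defined over $R$.

Denote translation by $\tau$ by $\mathsf T_\tau$. By \eqref{prod},
$c_{ij}$ is the isomorphism of line bundles
$$
\mathsf T_{-\tau_j}^*L_i\otimes\mathsf T_{\tau_i}^*L_j\longrightarrow
\mathsf T_{\tau_j}^*L_i\otimes\mathsf T_{-\tau_i}^*L_j
$$
which is multiplication by $e^{hp_{ij}}$ in our trivializations over
$V$. Both line bundles are defined over $R$. Evaluation at the origin
identifies the module of maps between them with the fiber of
\eqref{tors} at the point $(\tau_k)_{k\in I}$, since it does so after
the faithfully flat extension $R\subset\C[[h]]$. The value of $c_{ij}$
at the origin is the corresponding component of $\gamma_Z(h)$, and this
is rational over $R$ by Lemma~\ref{hens}. This proves the claim.

Put $B^Z=\bigoplus_bH^0(Z_R,\B_b)$, with the product defined by the
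$c_{ij}$. Its components are finitely generated and torsion-free, hence
free. By flat base change and the theorem on formal functions,
$B^Z\otimes\C[[h]]$ is the required algebra. In particular, $B^Z$ is
associative.
\end{proof}

\section{Approximation.}\label{app}

\subsection{The canonical Rees algebra.}\label{can}
By \eqref{kv}, we have $H^i(Y,\calo_Y)^T=H^i(X,\calo_X)=0$ for $i>0$. By
Propositions~\ref{smooth} and~\ref{eq}~(i), the family $Y/S$ has an
equivariant canonical quantization $\D$. Put
$$
\Rh=\bigoplus_{a\in\Gamma}H^0(Y,\D)_a.
$$
Again by \eqref{kv}, the components of $\Rh$ are free $\C[[h]]$-modules
of finite rank, and $\Rh/h\Rh=\Rb$. We record three pieces of additional
structure.
\begin{enumerate}
\renewcommand{\labelenumi}{(\alph{enumi})}
\item The monomials $t^a\in\Rh_a$ are central, and $t^at^b=t^{a+b}$.
\item Choose $c$ in the interior of $\Gamma$ such that $D_c$ is a very
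ample Cartier divisor and $c+e_i\in\Gamma$ for all $i$. Let $f_\alpha$
be a basis of $\Rh_c$, and put $g_{\alpha i}=t_if_\alpha\in\Rh_{c+e_i}$.
Then
$$
g_{\alpha i}\,t^c=f_\alpha\,t^{c+e_i}.
$$
\item Let $Z$, $I$ and $s$ be as in Subsection~\ref{strata}. By
Lemma~\ref{uniq}, the restriction of $\D$ to $N_Z$ is equivariantly
isomorphic to $\D_Z$. We get a homomorphism
$\phi_Z:\Rh\to B^Z\otimes\C[[h]]$. It sends elements of degree $a$ to
elements of degree $a_I=(a_i)_{i\in I}$, and it satisfies
$$
\phi_Z(g_{\alpha i})=s_i\,\phi_Z(f_\alpha),\qquad 1\leq i\leq r.
$$
\end{enumerate}

\subsection{Finitely many equations.}

\begin{prop}\label{green}
There exists a finitely presented $\Gamma$-graded $R$-algebra $\RR$
whose components are free of finite rank, with elements $t^a$,
$f_\alpha$, $g_{\alpha i}$ and homomorphisms $\phi_Z:\RR\to B^Z$ which
satisfy the identities in {\rm(a)}, {\rm(b)}, {\rm(c)}. Modulo $\m^2$,
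all these data are isomorphic to those of $\Rh$.
\end{prop}

\begin{proof}
We first express flatness by finitely many equations. Suppose that a
graded algebra $\mathcal P$ over a ring $k$ is given by generators $x_l$
of non-zero degree and homogeneous relations $\rho_u=\sum_l\rho_{ul}x_l$.
Then we have an exact sequence of graded left modules
\begin{equation}\label{pres}
\bigoplus_u\mathcal P\xrightarrow{(\rho_{ul})}\bigoplus_l\mathcal P
\xrightarrow{(x_l)}\mathcal P\to k\to0,
\end{equation}
where the shifts of degree are omitted. Choose a finite presentation of
$\Rb$. Since $\Rb$ is Noetherian, the kernel of the first map in
\eqref{pres} is generated by finitely many homogeneous vectors
$(\sigma_{\mu u})_u$.

The components of $\Rh$ are free. Hence the generators and relations of
$\Rb$ lift to generators and relations of $\Rh$, and the sequence
\eqref{pres} for $\Rh$ splits over $\C[[h]]$ in each degree. So the
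vectors $(\sigma_{\mu u})_u$ lift as well, and in $\Rh$ we have
\begin{equation}\label{syz}
\sum_u\sigma_{\mu u}\rho_{ul}=0\qquad\text{for all }\mu,l.
\end{equation}

Conversely, assume given homogeneous liftings of the $\rho_u$ and
$\sigma_{\mu u}$ to the free algebra over $R$, such that \eqref{syz}
holds in the quotient $\RR$ by the $\rho_u$. We claim that every $\RR_a$
is free, and we argue by induction on $\sum a_i$. For $a\neq0$, the
module $\RR_a$ is the cokernel of the second map in the degree $a$ part
of the complex
$$
\bigoplus_\mu\RR\to\bigoplus_u\RR\to\bigoplus_l\RR.
$$
By induction, the terms of this part are free over $R$. It is exact
modulo $\m$. Hence $\operatorname{Tor}_1^R(\RR_a,\C)=0$, which proves
the claim.

Now take as unknowns the coefficients of the following homogeneous
elements of the free algebra: the $\rho_u$, the $\sigma_{\mu u}$, and
representatives of $f_\alpha$, of $g_{\alpha i}$, and of $t^a$ for $a$
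in a finite generating set of $\Gamma$. Add the coordinates of the
elements $\phi_Z(x_l)$ in an $R$-basis of $B^Z$. Impose the following
identities in the quotient algebra: \eqref{syz}, the relations
$t^ax_l=x_lt^a$, a finite set of defining relations of the monoid
$\Gamma$, and those in (b). Each of them says that a homogeneous element
of fixed degree is a linear combination of the finitely many products
$w\rho_uw'$ of this degree, where $w$, $w'$ are words in the $x_l$. Add
the coefficients of these combinations to the unknowns. Finally, impose
$\phi_Z(\rho_u)=0$ and the identities in (c).

This is a finite system of polynomial equations. By
Proposition~\ref{model}, its coefficients lie in $R$, and $\Rh$ gives a
solution in $\C[[h]]$. By Greenberg's theorem \cite{Gr}, a solution of
such a system in the completion of an excellent henselian discrete
valuation ring can be approximated to any order by solutions in the ring
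itself. By Lemma~\ref{hens} this applies to $R$, and a solution
congruent to the given one modulo $\m^2$ defines $\RR$.
\end{proof}

\subsection{The period.}\label{per}
The approximation may change the period of the quantization. The
homomorphisms $\phi_Z$ keep this change under control.

\begin{proof}[Proof of Theorem~\ref{main}~(i).]
Let $\RR$ be the algebra of Proposition~\ref{green}. Since $c$ is in the
interior of $\Gamma$ and $D_c$ is very ample, $Y$ is covered by the
affine open sets $Y_\alpha=\Spec\Rb[f_\alpha^{-1}]$. Ore localization of
the algebras $\RR/\m^k\RR$, as in \cite[Remark 1.6]{BK}, gives in the
limit a $T$-equivariant sheaf $\D'$ of flat $\C[[h]]$-algebras on $Y$
with $\D'/h\D'=\calo_Y$. Since $\D'$ agrees with $\D$ modulo $h^2$, it
induces the same Poisson bracket.

The sections $t^a$ of $\D'$ are central. They are not zero divisors,
because $Y$ is integral. By (b), the section $f_\alpha^{-1}g_{\alpha i}$
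over $Y_\alpha$ becomes $t^{c+e_i}$ after multiplication by $t^c$. Hence
these sections glue to a central section $t'_i$ of weight $e_i$ which
lifts $t_i$. The homomorphism $a\mapsto t^a$ extends to $\Z^r$ once the
$t^a$ are inverted, and it sends $e_i$ to $t'_i$. Thus
$t^a=\prod(t'_i)^{a_i}$ for all $a\in\Gamma$.

The sections $t'_i$ make $\D'$ into an equivariant quantization of
$Y/S$. The algebra $A=\RR/(t^a-1)$ maps to the sections of its
restriction to the fiber $U$, and this map is an isomorphism modulo
$\m$. Therefore this restriction is $\widehat A$, and $\RR$ is a
filtered quantization.

Let $Z$ be a minimal stratum. Modulo $\m$, the map $\phi_Z$ is the
restriction of functions to $N_Z$. Hence it localizes to a map
$\D'\to\D_Z$, and by (c) this map sends $t'_i$ to $s_i$. We get a map
from the restriction of $\D'$ to $N_Z$ into $\D_Z$. It is the identity
modulo $h$, so it is an isomorphism. Since $\D_Z$ is canonical, all the
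coefficients of the $T$-invariant series $\Per(\D')-[\Omega]$ vanish on
$N_Z$. This holds for every $Z$, and by Proposition~\ref{res} the
coefficients of $\Per(\widehat A)-[\Omega]$ are combinations of divisor
classes.

The span of the divisor classes in $H^2_{DR}(U)$ is finite-dimensional,
so it vanishes on the complement to finitely many divisors. If $\Pic U$
is finite, this span is zero.
\end{proof}

\section{Complements.}\label{comp}

\subsection{The field of definition.}

\begin{proof}[Proof of Theorem~\ref{main}~(ii).]
The group $\mathcal G=\Aut(\overline K/L)$ acts semilinearly on
$\RR\otimes\overline K$ and fixes the $t^a$. We have to show that
$\gamma_Z\in G_Z(L)$ for each minimal stratum $Z\subset D_I$. An element
of $\overline K$ with finite $\mathcal G$-orbit lies in $L$, so we may
freely replace $\mathcal G$ by subgroups of finite index.

By the Nakayama Lemma, $\RR_a\otimes\C[[h]]=H^0(Y,\D')_a$. Let $a$ range
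over a translate of $\Gamma$ which lies far enough inside $\Gamma$. The
Koszul complex of the sections $t'_i$, $i\in I$, together with
\eqref{kv}, shows that
$$
H^0(\D')_a\Big/\sum_{i\in I}t'_iH^0(\D')_{a-e_i}
=H^0\big(\D'/(t'_i)_{i\in I}\big)_a.
$$
After tensoring with $\overline K$, these spaces form a graded ring
without unit. The operators $t'_i$ are determined by the $t^a$, so that
$\mathcal G$ acts on this ring. It is a product of domains indexed by
the components of $D_I$, and the factor which corresponds to $Z$ is
$\bigoplus_aB^Z_{a_I}\otimes\overline K$. We may assume that
$\mathcal G$ preserves this factor.

The graded ring of fractions of the factor has the field
$\overline K(Z)$ in degree $0$, and the rational sections of $\B_i$ in
degree $e_i$, $i\in I$. Thus $\mathcal G$ acts on $\overline K(Z)$,
hence on $Z_{\overline K}$. For large $a$, the sheaf $\B_{a_I}$ is
generated by its global sections. So the action preserves these sheaves,
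and therefore also the bimodules $\B_i$ and the isomorphisms $c_{ij}$.

Since $Z$ is defined over $\C$, there is also the standard action of
$\mathcal G$ on $Z_{\overline K}$. For $\sigma\in\mathcal G$, the two
actions differ by an automorphism $\psi_\sigma$ of the variety
$Z_{\overline K}$. It preserves the numerical class of the ample bundle
underlying $\B_{a_I}$, so we may assume that $\psi_\sigma$ is a
translation. The left and the right module structures on $\B_i$ differ
by the translation by $2\tau_i$. It follows that $2\tau_i$ is fixed by
the standard action, and $\tau_i\in Z(L)$.

The bimodules $\B_i$ are now defined over $L$. Hence $\psi_\sigma$
preserves the isomorphism class of an ample line bundle, and we may
assume that $\psi_\sigma$ is the identity. Then the two actions of
$\sigma$ on $\B_i$ differ by a scalar. Scalars commute with $c_{ij}$, so
the $c_{ij}$ are fixed by the standard action. Thus
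$\gamma_Z=(\tau_i,c_{ij})$ lies in $G_Z(L)$.
\end{proof}

\subsection{The corollaries.}

\begin{proof}[Proof of Corollary~\ref{an}.]
The field $K_\gamma$ consists of meromorphic functions on $\C$ which are
periodic with respect to $\operatorname{Ker}\gamma$. A formal series
which is algebraic over the field of convergent Laurent series is itself
convergent. This gives the first two claims.

The algebra $\RR$ and the elements $t^a$ are defined over a finitely
generated subalgebra $R_1\subset R$. For each $a$, the component of
degree $a$ of the corresponding $R_1$-algebra becomes free of rank
$\dim\Rb_a$ after one inverts a non-zero element of $R_1$. In the same
way, each multiplication map by $t^b$ becomes a split injection. This
gives countably many non-zero finitely valued functions on $\C$, each
with countably many zeros and poles.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{k2}.]
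Let $Z$ be a minimal stratum of dimension $g$. The iterated residue of
$\Omega^n$ along $Z$ is a non-zero holomorphic $g$-form. It is also a
rational linear combination of forms
$d\log u_1\wedge\dots\wedge d\log u_g$, because such combinations are
stable under taking residues. On a small open subset $Z^\circ\subset Z$,
its cohomology class is non-zero by \cite[\S3.2]{De}, and it becomes
rational after division by $(2\pi i)^g$. But this class has type $(g,0)$
in the pure Hodge structure $W_gH^g(Z^\circ)$. Therefore $g=0$.

At the point $Z$, the matrix $(p_{ij})$ is, up to sign, inverse to the
matrix of double residues of $\Omega$. So its entries are rational, and
$K_\gamma=\C(e^{\kappa h})$ for some non-zero $\kappa\in\Q$.
\end{proof}

\section{Discussion.}\label{dis}

\subsection{}
We expect that the canonical quantization is defined over $R_\gamma$
even when $\Pic U$ is infinite, but we have not proved this. The classes
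which escape Proposition~\ref{res} correspond to moduli of $U$ that are
not seen on any single minimal stratum. For a rational surface with a
cycle of rational curves at infinity, these moduli are recorded by the
monodromy of line bundles around the cycle. To extend our argument, one
would need an exact formula for the monodromy of the quantized line
bundles.

\subsection{}
Greenberg's theorem gives algebraic functions on $G$, with no control
over their branching or their poles. In the standard examples the
relations are rational on an isogenous cover of $G$, and the algebras
which correspond to torsion points of $G$ are finite over their centers.
We do not know whether either statement holds for all varieties of
logarithmic type.

\subsection{}
The questions in \cite{K1} are asked for the quantization defined by a
formality morphism. Throughout the paper, ``canonical'' has referred
instead to the period of \cite{BK}, which involves no choices. We have
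neither used nor proved a comparison between the two.

\subsection{}
It is observed in \cite[\S7]{BK} that one cannot expect a sheaf of
algebras over an actual disc in the $h$-plane, since the radius of
convergence shrinks together with the open set. Formula \eqref{prod}
shows how this fits with Corollary~\ref{an}. The product moves points of
$N_Z$ by a distance proportional to $h$, so for a numerical value of $h$
it does not act on the functions on a small open set. It is nevertheless
defined, for all $h$, on global functions of finite weight.

\end{document}
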